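# Width-$w$ Branching Programs Are Testable with $\mathrm{poly}(w/\varepsilon)$ Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every regular language can be tested with a number of queries that does not depend on the length of the input. In 2002, Newman extended this theorem to oblivious read-once branching programs of width $w$, that is, to $w$-state automata whose transitions may change at every position. His tester makes $(2^w/\varepsilon)^{O(w)}$ queries. We show that $(w/\varepsilon)^{O(1)}$ queries suffice. More generally, every nondeterministic read-once branching program of size $s$ on $n$ letters, oblivious or not, can be tested with one-sided error and $(s/\varepsilon n)^{O(1)}$ queries. This also gives a polynomial tester for read-once And/Or formulas, for which the known bound was quasipolynomial. Our tester is adaptive, and this is unavoidable: we exhibit programs on which non-adaptive testers need $(w/\varepsilon)^{\Omega(\log(w/\varepsilon))}$ queries.

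## 1 Introduction

A property tester [9] reads a few letters of a long word. It must tell the words of a language from the words that are *$\varepsilon$-far* from it, in which at least an $\varepsilon$-fraction of the letters have to be changed. A basic goal of the area is to understand when a language that is easy to recognise is also easy to test.

Alon, Krivelevich, Newman and Szegedy [1] proved that every regular language can be tested with $\tilde O(1/\varepsilon)$ queries. Following work of Bathie and Starikovskaya [4], Bathie, Fijalkow and Mascle [3] determined the complexity of each regular language for non-adaptive testers with one-sided error. On long inputs it is $0$, $\Theta(1/\varepsilon)$ or $\Theta(\log(\varepsilon^{-1})/\varepsilon)$.

These results treat the automaton as a constant. Their proofs use strongly connected components and periods, which are available because the same transitions apply at every position. Newman showed that bounded memory alone is enough for testability, but at a much higher price.

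**Fact 1.1 (From [13]).** The language of an oblivious read-once branching program of width $w$ can be tested with $(2^w/\varepsilon)^{O(w)}$ queries.

To our knowledge, this is still the best general bound. The exponent of $1/\varepsilon$ grows with the width, and even for constant $\varepsilon$ the bound says nothing once $w$ is much larger than $\sqrt{\log n}$. Is the true cost of memory exponential in the number of states, or polynomial?

In this article, we show that it is polynomial. In fact, neither bounded width nor a fixed reading order is needed. It is enough that the program be small compared with the distance to be detected.

### 1.1 Related work

**Testing branching programs and formulas.** Newman's theorem is an early example of *massively parametrised* testing, in which the tester knows a large description of the property (see the survey [14]). Chakraborty et al. [6] use it to test $st$-connectivity in the orientation model. Constant-query testability extends neither to read-twice programs of width three [8] nor to oblivious read-once programs of almost linear size [5]. Fischer, Goldhirsh and Lachish [7] tested the satisfying assignments of a read-once And/Or formula with $(1/\varepsilon)^{O(\log(1/\varepsilon))}$ queries.

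**Testing other formal languages.** Lachish, Newman and Shapira [12] conjectured that the query complexity of a language is at most exponential in its space complexity. Context-free languages can require $n^{\Omega(1)}$ queries [1], and nearly tight bounds for Dyck languages were obtained recently [10, 16].

### 1.2 Main result and overview of the paper

Formal definitions are in Section 2. Programs may be nondeterministic, and the alphabet is an arbitrary finite set.

**Theorem 1.2.** There is an absolute constant $\alpha$ with the following property. The language of any read-once branching program of size $s$ on words of length $n$ has an $\varepsilon$-tester with perfect completeness that makes
$$O\big((s/(\varepsilon n))^{\alpha}\big)$$
queries. In particular, programs of width $w$ can be tested with $O((w^2/\varepsilon)^\alpha)$ queries. The hidden constants are absolute.

Thus read-once programs of linear size are testable with $\mathrm{poly}(1/\varepsilon)$ queries. For constant $\varepsilon$, those of size $n^{1+o(1)}$ are testable with $n^{o(1)}$ queries.

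**Corollary 1.3.** The following properties can be tested with perfect completeness.

1. Satisfying a given read-once formula with And, Or and Not gates, with $O(\varepsilon^{-\alpha})$ queries.
2. Acceptance by a one-pass machine with $S(n)$ bits of memory, even a nondeterministic and non-uniform one, with $2^{O(S(n))}\cdot O(\varepsilon^{-\alpha})$ queries.

*Proof.* For the first item, push negations to the leaves, and translate And into series composition and Or into parallel composition. The resulting program has size at most $n$. For the second, the memory states form a program of width $2^{S(n)}$. ∎

The second item is the bound conjectured in [12], in the case of one-pass machines.

The testers for regular languages in [1, 3, 4] are non-adaptive. No such tester can achieve Theorem 1.2.

**Theorem 1.4.** For infinitely many $w$, there are an $\varepsilon\in(0,1)$ and a program of width $w$ over $\{0,1\}$ for which every non-adaptive $\varepsilon$-tester, even with two-sided error, makes $(w/\varepsilon)^{\Omega(\log(w/\varepsilon))}$ queries.

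To reject an input, our tester finds a *blocking cut*: a set of failed tests that meets every source–sink path of the program. This object plays the role of the blocking factors and sequences of [3].

We search for a cut by recursion on the ratio $\rho$ between the size of the program and the distance of the input. The recursion has depth $O(\log\rho)$, so making $\mathrm{poly}(\rho)$ calls at each level would give only a quasipolynomial bound. We make, in expectation, $O(1)$ calls with ratio $0.99\rho$ and $\delta^{-O(1)}$ calls with ratio about $\delta\rho$, for each dyadic $\delta<1$.

Section 3 uses recursive calls to *clean* a part of the program, by disconnecting all the pairs of points between which the ratio is small. Section 4 gives the main algorithm, which looks at the cleaned program to decide whether to zoom in on a smaller part or to spend more on the current one. The central step is Lemma 4.6, which shows that it rarely has to spend more. Section 5 proves the lower bounds.

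Several ingredients have precedents. Cutting a program at places where its states can reach one another goes back to [1, 13]. A recursion in which the relative distance improves is used for formulas in [7]. Combining many cheap samples with a few expensive ones is the idea behind precision sampling [2]. We implement it by the splitting and roulette method of Monte Carlo simulation [11].

**Scope of the results.** We work with the Hamming distance and count only queries. We have not optimised the constants, and the proof gives $\alpha=200000$. For a fixed automaton the bounds of [3] remain much better. The point of Theorem 1.2 is that one polynomial works for all programs.

## 2 Preliminaries

**Branching programs.** A *branching program* on $\Sigma^n$ is a finite acyclic directed multigraph with a source and a sink. Each edge is either unlabelled or labelled by a test "$x[i]\in A$", where $\emptyset\ne A\subseteq\Sigma$. A word $x$ is accepted if it passes all the tests on some source–sink path. The program is *read-once* if no source–sink path tests a position twice. Its *size* is its number of labelled edges.

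A *program of width $w$* has layers $V_0,\dots,V_n$ of at most $w$ vertices each, with the source in $V_0$ and the sink in $V_n$. Every edge goes from some $V_{i-1}$ to $V_i$ and tests position $i$. Other fixed reading orders are obtained by renumbering the positions. After merging parallel edges, such a program has size at most $w^2n$.

**Property testing.** An *$\varepsilon$-tester* knows the program and queries letters of $x$. With probability at least $2/3$, it accepts if $x$ is in the language and rejects if $x$ is at Hamming distance at least $\varepsilon n$ from it. It has *perfect completeness* if it never rejects a word of the language. It is *non-adaptive* if its queries do not depend on earlier answers.

**Networks and blocking cuts.** A *network* $\mathcal N$ is a finite acyclic directed multigraph with edge weights $\omega(e)\ge0$ and two designated sets of vertices, the *sources* and the *sinks*. Its total weight is $\omega(\mathcal N)$. A *route* is a directed path from a source to a sink.

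An unknown set $B$ of edges is *blocked*, and a query reveals whether a given edge is in $B$. Let $d(B)$ be the least weight of blocked edges on a route, or $+\infty$ if there is no route. We call $B$ *$\rho$-heavy* if
$$\rho\cdot d(B)>\omega(\mathcal N).$$
A *blocking cut* is a subset of $B$ that meets every route. We fix $\alpha=200000$ and $\Lambda=2^{98}$.

**Theorem 2.1.** For every network $\mathcal N$ and every $\rho>0$, there is a randomised algorithm $\mathrm{Search}(\mathcal N,\rho)$ such that:

1. for every $B$, it makes at most $\Lambda\rho^\alpha$ queries in expectation;
2. if $B$ is $\rho$-heavy, then with probability at least $1/2$ the blocked edges that it discovers form a blocking cut.

*Proof of Theorem 1.2 from Theorem 2.1.* Give weight $1$ to labelled edges and $0$ to the others. Let $B$ be the set of edges whose test fails on $x$. A query to $B$ costs at most one query to $x$. Since the program is read-once, the failed tests of a route can be repaired independently, so $d(B)$ is the distance from $x$ to the language.

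If the language is empty or $s<\varepsilon n$, no query is needed. Otherwise let $\rho=2s/(\varepsilon n)$, so that $B$ is $\rho$-heavy whenever $x$ is $\varepsilon$-far. Run Search four times, allowing each run at most $4\Lambda\rho^\alpha$ queries, and reject if a blocking cut is found. An accepted word has no blocking cut. On a far word, each run succeeds with probability at least $1/4$ by Markov's inequality, and $1-(3/4)^4>2/3$. ∎

We say that Search is *available up to $\rho$* if Theorem 2.1 holds for all networks and all parameters in $(0,\rho]$. It is available up to $1$ with no queries, because for $\rho\le1$ a set can be $\rho$-heavy only if there is no route.

**Points and potentials.** We view each edge as a directed segment over which its weight is spread uniformly. A *point* is a vertex or a point of such a segment. We write $u\le v$ if $v$ is reachable from $u$, and set
$$[u,v]=\{u' : u\le u'\le v\}.$$
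The weight of this set is written $\omega[u,v]$. It counts *all* the paths from $u$ to $v$.

Our algorithms delete the edges that they find to be blocked, and the notation above refers to the current graph. We sometimes subdivide edges. A piece of an edge is blocked exactly when the edge is, and when a piece is found to be blocked we delete the whole edge.

A *potential* is a continuous function $\varphi$ on points, affine on each edge, that increases by at most $\omega(e)$ along each blocked edge $e$ and does not increase along other edges. Hence every path from $u$ to $v$ has blocked weight at least $\varphi(v)-\varphi(u)$. Potentials are used only in the analysis.

## 3 Cleaning a network

If $\varphi(v)-\varphi(u)$ is large compared with $\omega[u,v]$, then one call to Search with a small parameter is likely to disconnect $u$ from $v$. In this section we eliminate all such pairs, without knowing $\varphi$, at a cost that does not depend on how many there are.

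Set $\eta=1/1000$ and $\kappa=1/(1-10\eta)=100/99$.

**Theorem 3.1.** Let $r,\ell>0$ and $0<\gamma\le\eta^2$, and assume that Search is available up to $\kappa r$. Let $H$ be a weighted acyclic graph of total weight at most $\ell$. There is a procedure $\mathrm{Clean}(H,\ell,r,\gamma)$ that makes at most $\gamma^{-20}\Lambda(\kappa r)^\alpha$ queries in expectation and has the following guarantee. For every potential $\varphi$, with probability at least $1-\gamma$, the resulting graph satisfies
$$\varphi(v)-\varphi(u)\le\frac{\omega[u,v]+\gamma\ell}{r}\qquad\text{for all }u\le v. \tag{1}$$

### 3.1 Flat graphs

Fix a potential $\varphi$. For $\mu,h>0$, a graph is *$(\mu,h)$-flat* if $\varphi(v)-\varphi(u)\le h$ whenever $u\le v$ and $\omega[u,v]\le\mu$.

**Lemma 3.2.** In a $(\mu,h)$-flat graph, $\varphi(v)-\varphi(u)\le h(1+\omega[u,v]/\mu)$ for all $u\le v$.

*Proof.* Fix a path from $u_0=u$ to $v$. Let $u_{i+1}$ be the first point after $u_i$ on this path with $\omega[u_i,u_{i+1}]\ge\mu$, or $v$ if there is none. The first such point is well defined, because $\omega[u_i,\cdot\,]$ is non-decreasing and right-continuous along the path.

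Flatness applies to $u_i$ and each point strictly between $u_i$ and $u_{i+1}$. By continuity, $\varphi(u_{i+1})-\varphi(u_i)\le h$. By acyclicity, the sets $[u_i,u_{i+1}]\subseteq[u,v]$ meet only at their endpoints. All but the last have weight at least $\mu$, so there are at most $1+\omega[u,v]/\mu$ of them. ∎

**Lemma 3.3.** Suppose that a graph is $(\mu',\eta h)$-flat but not $(\mu,h)$-flat. Then it has a chain of points $u_0\le\dots\le u_4\le v_0\le\dots\le v_4$ such that:

1. $\omega[u_0,v_4]\le\mu$;
2. $\min_{[v_0,v_4]}\varphi-\max_{[u_0,u_4]}\varphi>h/\kappa$;
3. the sets $[u_{i-1},u_i]$ and $[v_{i-1},v_i]$, for $1\le i\le4$, all have weight greater than $\mu'$.

*Proof.* Take $u_0\le v_4$ with $\omega[u_0,v_4]\le\mu$ and $\varphi(v_4)-\varphi(u_0)>h$. Let $u_4$ be minimal for reachability among the points of $[u_0,v_4]$ with potential at least $\varphi(u_0)+5\eta h$. It exists because these points form a non-empty finite union of closed segments. By minimality and continuity, $\varphi(u_4)=\varphi(u_0)+5\eta h$, and this is the maximum of $\varphi$ on $[u_0,u_4]$.

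Similarly, let $v_0$ be maximal among the points of $[u_4,v_4]$ with potential at most $\varphi(v_4)-5\eta h$. Then $\varphi(v_0)=\varphi(v_4)-5\eta h$ is the minimum of $\varphi$ on $[v_0,v_4]$. This proves the first two items.

Finally, cut a path from $u_0$ to $u_4$ into four pieces, on each of which $\varphi$ increases by $5\eta h/4$. Do the same from $v_0$ to $v_4$. The third item follows from $(\mu',\eta h)$-flatness. ∎

### 3.2 The cleaning procedure

Deleting edges can destroy flatness, because it makes the sets $[u,v]$ smaller. We therefore show that the graph is flat during most rounds, and stop at a random one.

> **Algorithm 1: $\mathrm{Clean}(H,\ell,r,\gamma)$.**
> If $r\le1$, return. Otherwise let $K=\lceil4\gamma^{-17}\rceil$ and draw $j^*$ uniformly from $\{1,\dots,K\}$. In round $j=1,2,\dots$:
>
> 1. Run $\mathrm{Clean}(H,\ell,\gamma r/\eta,\gamma^2)$.
> 2. If $j=j^*$, return.
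> 3. If $H$ has positive weight, draw four independent points $a_1,\dots,a_4$ of $H$ in proportion to weight. If $a_1\le a_2\le a_3\le a_4$, subdivide at these points and run Search with parameter $\kappa r$ on the network $[a_1,a_4]$. Its sources are the vertices of $[a_1,a_2]$ and its sinks are those of $[a_3,a_4]$. Delete from $H$ the edges found to be blocked.

*Proof of Theorem 3.1.* Put $\mu=\gamma\ell$ and $h=\mu/r$. By Lemma 3.2, inequality (1) holds if the final graph is $(\mu,h)$-flat. We prove that this has probability at least $1-\gamma$, by induction on the depth of the recursion. The depth is finite since $\gamma r/\eta\le\eta r$.

If $r\le1$, flatness is automatic, as $\varphi(v)-\varphi(u)\le\omega[u,v]$.

Let $r>1$ and $\mu'=\gamma^2\ell$. By induction, each execution of Step 1 leaves a $(\mu',\eta h)$-flat graph with probability at least $1-\gamma^2$. Imagine that all $K$ rounds are executed. Call a round *bad* if the graph after its Step 1 is $(\mu',\eta h)$-flat but not $(\mu,h)$-flat.

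In a bad round, fix a chain given by Lemma 3.3 and define two boxes:
$$O=[u_0,u_1]\times[u_3,u_4]\times[v_0,v_1]\times[v_3,v_4],$$
$$I=[u_1,u_2]\times[u_2,u_3]\times[v_1,v_2]\times[v_2,v_3].$$
The round is *productive* if $(a_1,\dots,a_4)\in O$ and Search finds a blocking cut. The first event has probability at least $(\mu'/\ell)^4=\gamma^8$. When it occurs, the network given to Search has weight at most $\mu=rh$, and each of its routes has blocked weight greater than $h/\kappa$. Its blocked set is therefore $\kappa r$-heavy. So, given the past, a bad round is productive with probability at least $\gamma^8/2$.

In a productive round, $[u_1,u_3]\subseteq[a_1,a_2]$ and $[v_1,v_3]\subseteq[a_3,a_4]$. Any path from the first set to the second contains a route of the searched network. Thus, in all later graphs, no point of $[u_1,u_3]$ reaches a point of $[v_1,v_3]$, where these two sets are taken in the graph of the productive round.

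We claim that the boxes $I$ of productive rounds are pairwise disjoint. Suppose that $I$ meets the box $I'$ of a later productive round, with chain $u_i',v_i'$. There are then points
$$b_1\in[u_1,u_2]\cap[u_1',u_2'],\qquad b_2\in[u_2,u_3]\cap[u_2',u_3'].$$
The later graph is a subgraph of the earlier one. In the earlier graph we therefore have $u_1\le b_1\le u_2'\le b_2\le u_3$, so $u_2'\in[u_1,u_3]$. Likewise $v_2'\in[v_1,v_3]$. But $u_2'$ reaches $v_2'$ in the later graph, a contradiction.

Each box $I$ has product measure at least $\gamma^8\ell^4$, out of a total of at most $\ell^4$. So there are at most $\gamma^{-8}$ productive rounds, and at most $2\gamma^{-16}$ bad rounds in expectation. The graph returned in round $j^*$ fails to be $(\mu,h)$-flat with probability at most
$$\gamma^2+2\gamma^{-16}/K\le\gamma.$$

For the cost, note that $\gamma/\eta\le\sqrt\gamma$ and $\alpha\ge80$. By induction, the expected number of queries is at most
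$$K\big(\gamma^{-40}(\gamma/\eta)^\alpha+1\big)\Lambda(\kappa r)^\alpha\le10\gamma^{-17}\Lambda(\kappa r)^\alpha\le\gamma^{-20}\Lambda(\kappa r)^\alpha.\qquad∎$$

## 4 Finding a blocking cut

The following statement implies Theorem 2.1 by induction.

**Theorem 4.1.** Let $\rho>1$. If Search is available up to $0.99\rho$, then Theorem 2.1 holds for the parameter $\rho$.

**Idea of the proof.** We lay the network out along a time line and work in a window of time. Suppose that, within a short interval of the window, every remaining route can switch to every other one. The two sides of this interval then behave almost like a series composition, and we continue on one side with cheaper cleaning. If there is no such interval, we stay in the window and use more expensive cleaning. Cheap attempts are multiplied and expensive attempts are thinned out.

Each split loses a little of the distance. Lemma 4.6 shows that the total loss is small, however many splits there are. Lemma 4.5 shows that an attempt can get stuck only in a window whose relative distance is at least $4\%$ below the initial one. Together they imply that the attempts cannot all end this way.

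### 4.1 The algorithm

**The time line.** We may assume that $\mathcal N$ has an edge. We may also assume that all weights are positive. Indeed, there are finitely many sets $B$ and heaviness is a strict inequality, so a small enough increase of the weights keeps every $\rho$-heavy set $\rho$-heavy.

Let $m=\omega(\mathcal N)$. Number the edges $e_1,\dots,e_t$ so that every path uses them in increasing order. Divide $[0,m]$ into consecutive *slots* of lengths $\omega(e_1),\dots,\omega(e_t)$. We unfold the network as follows.

- Replace each vertex $v$ by copies $(v,0),\dots,(v,t)$, joined in this order by unblocked edges of weight $0$.
- Replace $e_i=(u,v)$ by an edge from $(u,i-1)$ to $(v,i)$, with the same weight and the same blocked status.
- Take the sources in layer $0$ and the sinks in layer $t$.

This preserves routes and blocking cuts. From now on $\mathcal N$ denotes the unfolded network.

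We give each point a *time* by mapping every edge between layers $i-1$ and $i$ affinely onto the $i$th slot. A route $P$ has exactly one point $P(y)$ at each time $y\in[0,m]$. At each time $z$ interior to a slot, exactly one point $\xi(z)$ lies on an edge of positive weight. The weight of a set $Z$ of points is the Lebesgue measure of $\{z:\xi(z)\in Z\}$. In particular, the points with times in an interval $J$ have weight at most $|J|$ in any subgraph.

**Windows and cells.** For each *level* $k\ge0$, set
$$\delta_k=2^{-20-k},\qquad\sigma_k=\delta_k^4,\qquad\gamma_k=\delta_k^6.$$
Set $r_0=0.98\rho$, and $r_k=\delta_k\rho$ for $k\ge1$. For every $k$ we have $r_k\ge\delta_k\rho$ and $\kappa r_k\le0.99\cdot2^{-k}\rho$.

A *window* is a closed interval $J\subseteq[0,m]$. It is *tiny* if it is no longer than the shortest slot. At level $k$, we divide $J$ into $1/\sigma_k$ equal *cells*. The cells in the middle half of $J$ are *central*. A cell $[y,y']$ is *mixing* in a subgraph $H$ if
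$$P(y)\le P'(y')\text{ in }H\qquad\text{for all routes }P,P'\text{ of }H.$$
This condition can be checked without queries.

> **Algorithm 2: $\mathrm{Explore}(H,J,k)$.** Each call works on its own copy of $H$.
>
> 1. Run Clean on the part of $H$ with times in $J$, with parameters $|J|,r_k,\gamma_k$.
> 2. If $k=0$ and $J$ is tiny, query the at most two edges $e_i$ whose slots overlap $J$ in positive length, and delete those that are blocked.
> 3. If $H$ has no route, report *success* and return.
> 4. (*Split.*) If $J$ is not tiny and has a mixing central cell, let $J_1,J_2$ be the windows to the left and to the right of the first such cell. Make $32$ independent trials. In each, draw $z$ uniformly from $J$, and if $z\in J_i$ for some $i$, call $\mathrm{Explore}(H,J_i,k+1)$.
> 5. (*Retreat.*) If there was no split and $k\ge1$, call $\mathrm{Explore}(H,J,k-1)$ with probability $1/32$.

The algorithm $\mathrm{Search}(\mathcal N,\rho)$ consists of $2^{96}$ independent runs of $\mathrm{Explore}(\mathcal N,[0,m],0)$. If any call succeeds, a blocking cut has been discovered.

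In a split we have $|J|/4\le|J_i|\le3|J|/4$. Tiny windows are never split, and a branch has no more retreats than splits. The recursion therefore has bounded depth.

### 4.2 The number of queries

The *walk* is the variant of Explore in which $32$ is replaced by $1$ in Steps 4 and 5. It is a single random sequence of calls.

**Observation 4.2.** Let $f$ be a nonnegative function of the history of a call, up to and including its Step 3. The expected sum of $f$ over the calls of level $k$ in Explore is $32^k$ times the same expectation in the walk.

Indeed, each split multiplies the expected number of copies of a history by $32$, each retreat divides it by $32$, and the level is the number of splits minus the number of retreats.

Let $N_k$, $S_k$ and $F_k$ be the numbers of calls, splits and retreats at level $k$ in the walk. The level starts at $0$ and moves by steps of one, so $F_0=0$ and
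$$F_{k+1}\le S_k\le F_{k+1}+1,\qquad N_k\le S_k+F_k+1. \tag{2}$$

**Lemma 4.3.** For every $B$, Search makes at most $\Lambda\rho^\alpha$ queries in expectation.

*Proof.* A split at level $k$ ends the walk with probability $\sigma_k$, namely when $z$ falls in the removed cell. The walk ends only once, so $\mathbb E[S_k]\le1/\sigma_k$. By (2), $\mathbb E[N_k]\le3/\sigma_k$.

The walk makes at most two queries in Step 2, and it makes them at level $0$. By Observation 4.2 and Theorem 3.1, the expected cost of one run of Explore is at most
$$2+\sum_{k\ge0}32^k\cdot3\delta_k^{-4}\cdot\delta_k^{-120}\Lambda(0.99\cdot2^{-k}\rho)^\alpha\le2+6\cdot2^{2480}\cdot0.99^\alpha\Lambda\rho^\alpha.$$
Multiply by $2^{96}$. Since $0.99^\alpha\le2^{-2580}$, the total is at most $2^{97}+\Lambda\rho^\alpha/2\le\Lambda\rho^\alpha$. ∎

### 4.3 Slabs and values

Assume from now on that $B$ is $\rho$-heavy. For a vertex $v$, let $D(v)$ be the least blocked weight of a path from a source to $v$, or $+\infty$ if there is none. Put $\Phi(v)=\min(\rho D(v),m)$, and extend $\Phi$ affinely to the edges. Then $\Phi/\rho$ is a potential, and $\Phi$ equals $0$ at the sources and $m$ at the sinks.

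We call the cleaning of a call *correct* if, after Step 1,
$$\Phi(v)-\Phi(u)\le\frac{\rho}{r_k}\big(\omega[u,v]+\gamma_k|J|\big)\quad\text{for all }u\le v\text{ with times in }J. \tag{3}$$
Given the past, this has probability at least $1-\gamma_k$. Recall that $\rho/r_k\le1/\delta_k$.

When the current graph has a route, we write
$$\mathrm{lo}(y)=\min_P\Phi(P(y)),\qquad\mathrm{hi}(y)=\max_P\Phi(P(y)),$$
where $P$ ranges over its routes.

We attach to each call a possibly empty interval $T$, its *slab*, with the following invariant. If the window is $J=[a,b]$ and $T=[p,q]$ is non-empty, then every route $P$ of the graph received by the call satisfies
$$\Phi(P(a))\le p\qquad\text{and}\qquad\Phi(P(b))\ge q. \tag{4}$$
The *value* of the call is $M=|T|/|J|$.

The first call has slab $[0,m]$ and value $1$. A retreat keeps the slab. Consider a split at the cell $[y,y']$ after a correct cleaning, and let $g=2\sigma_k|J|/\delta_k$. Mixing and (3) give $\mathrm{hi}(y')\le\mathrm{lo}(y)+g$. We give $J_1$ and $J_2$ the slabs
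$$T_1=T\cap(-\infty,\mathrm{lo}(y)],\qquad T_2=T\cap[\mathrm{lo}(y)+g,+\infty).$$
They are disjoint and satisfy (4).

**Pruning.** For the rest of the analysis, a call of value less than $1/2$ is not executed, and a call whose cleaning is incorrect stops after Step 3. This can only decrease the probability of success. From now on, Explore, the walk and the numbers $N_k,S_k,F_k$ refer to these pruned processes and count only executed calls. Observation 4.2 and (2) remain valid.

**Lemma 4.4.** A call of level $k$ has value $M\le4/\delta_k$. If it splits, the values $M_1,M_2$ of the two new windows satisfy
$$M-\frac{2\sigma_k}{\delta_k}\le\frac{|J_1|}{|J|}M_1+\frac{|J_2|}{|J|}M_2\le M.$$

*Proof.* The second statement says that $|T|-g\le|T_1|+|T_2|\le|T|$.

The first statement holds for the initial call. Any other call has a parent, say of level $j$ with window $J$ and slab $T$, whose cleaning was correct and left a route. Applying (3) and (4) to that route gives $|T|\le2|J|/\delta_j$. After a retreat, the value is at most $2/\delta_j=4/\delta_{j-1}$. After a split, it is at most $8/\delta_j=4/\delta_{j+1}$. ∎

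A *dead end* is an executed call of level $0$ with a correct cleaning that neither succeeds nor splits.

**Lemma 4.5.** A dead end has value at most $0.96$.

*Proof.* The slab has positive length, so by (4) every route uses a blocked edge whose slot overlaps $J$ in positive length. If $J$ were tiny, Step 2 would delete all such edges and the call would succeed. So $J$ is not tiny, and no central cell is mixing.

Let $c=\sigma_0|J|$ be the length of a cell, and put $\lambda=1/0.98$ and $A=\lambda(1+\delta_0^2)c$. For points $u\le v$ with times in one cell, (3) gives $\Phi(v)-\Phi(u)\le A$. Hence each of $\mathrm{lo}$ and $\mathrm{hi}$ increases by at most $A$ over a cell.

Say that a route $P$ is *thin* on a cell $[y,y']$ if $\omega[P(y),P(y')]\le c/2$. Along such a route, $\Phi$ increases by at most $A-\lambda c/2$ over the cell. If neither $P$ nor $P'$ is thin on the cell, then $[P(y),P(y')]$ and $[P'(y),P'(y')]$ intersect, so $P(y)\le P'(y')$. In particular, every central cell has a thin route.

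Consider two consecutive central cells $[y_0,y_1]$ and $[y_1,y_2]$. We claim that one of $\mathrm{lo}$ and $\mathrm{hi}$ increases by at most $2A-\lambda c/2$ from $y_0$ to $y_2$. Let $P$ attain $\mathrm{lo}(y_0)$ and let $P'$ attain $\mathrm{hi}(y_1)$.

- If $P$ is thin on the first cell, the claim holds for $\mathrm{lo}$.
- If $P'$ is thin on the first cell, it holds for $\mathrm{hi}$.
- Otherwise $P(y_0)\le P'(y_1)$, so $\mathrm{hi}(y_1)\le\mathrm{lo}(y_0)+A$. A thin route on the second cell gives $\mathrm{lo}(y_2)\le\mathrm{hi}(y_1)+A-\lambda c/2$, and the claim holds for $\mathrm{lo}$.

The central cells form $1/(4\sigma_0)$ disjoint consecutive pairs. By (4), the sum $\mathrm{lo}+\mathrm{hi}$ increases by at least $2|T|$ over $J$. Therefore
$$2|T|\le\frac{2A}{\sigma_0}-\frac{\lambda c}{8\sigma_0}=2\lambda\Big(\frac{15}{16}+\delta_0^2\Big)|J|\le2\cdot0.96\,|J|.\qquad∎$$

### 4.4 Retreats are rare

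The bound $\mathbb E[N_k]\le3/\sigma_k$ controls the cost, but it is too weak to control the losses in Lemma 4.4. We now improve it for the pruned walk.

**Lemma 4.6.** For every $k\ge0$, we have $\mathbb E[N_k]\le\delta_k^{-2}$.

**Idea of the proof.** Suppose that a cell is not mixing, but is later split at a mixing cell inside it. Some of the weight that prevented mixing must have dropped out in between. Cleaning guarantees that this weight is not too small, and each point can drop out only once.

*Proof.* Consider a third pruned process, in which every split makes exactly one call on each of $J_1$ and $J_2$, and every retreat makes its call. Its executed calls form a random finite tree, and we call them *nodes*. The walk has the same law as the sequence of nodes whose window contains an independent uniform time in $[0,m]$. So $\mathbb E[F_k]$ is the expected sum of $|J|/m$ over the nodes that retreat at level $k$.

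Fix an outcome of this tree. Windows, slabs and graphs shrink along each branch. Two nodes that are not on a common branch have disjoint windows and disjoint slabs. We ignore the finitely many times that are endpoints of slots or cells.

A time $z$ is *active* at a node if all of the following hold:

- $z$ belongs to its window;
- $\Phi(\xi(z))$ belongs to its slab;
- $\xi(z)$ lies on a route of the graph that it receives.

A time that is active at a node is active at all its ancestors.

Let $\nu$ be a node that retreats at level $k$ with a window $J$ that is not tiny. Let $H$ be its graph after cleaning, and let $c=\sigma_k|J|$. A descendant of $\nu$ is *fine* if it is the first node on its branch whose window has length at most $c/4$. Its window then has length more than $c/16$, and its slab has length at least $c/32$ because its value is at least $1/2$. Distinct fine nodes have disjoint windows and disjoint slabs.

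We say that a time $z\in J$ is *lost at $\nu$* if

- **(a)** it lies in the window of no fine node, or
- **(b)** it is active at $\nu$ but at no fine node.

**Claim 4.7.** The times lost at $\nu$ have measure at least $\delta_k|J|/400$.

*Proof of the claim.* We associate with each central cell $I=[y,y']$ a set of lost times of measure at least $\delta_kc/100$.

*Case 1: at most one fine window is contained in $I$.* Then at most three fine windows meet $I$, and they cover at most $3c/4$ of it. The remaining times of $I$ are lost by (a).

*Case 2: $I$ contains the windows of two fine nodes.* Call them $\nu_1,\nu_2$ from left to right, and let $U_1,U_2$ be their slabs. Since $I$ is not mixing, $H$ has routes $P_1,P_2$ with
$$P_1(y)\not\le P_2(y'). \tag{5}$$

Fix $i\in\{1,2\}$. By (4), the function $\Phi$ along $P_i$, clipped to $U_i$, increases by $|U_i|\ge c/32$ over $J$. Divide $J$ into three intervals: the part before $I$, the cell $I$, and the part after $I$. Over one of them, say $[a_i,b_i]$, the clipped function increases by at least $c/96$. So there is an interval $[p_i,q_i]\subseteq U_i$ of length at least $c/96$ with
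$$\Phi(P_i(a_i))\le p_i,\qquad\Phi(P_i(b_i))\ge q_i.$$

Among the pairs $u\le v$ in $[P_i(a_i),P_i(b_i)]$ with $\Phi(u)\le p_i$ and $\Phi(v)\ge q_i$, choose one with the least time difference. It exists by compactness. Let $Z_i=[u,v]$, taken in $H$. By minimality and continuity, $\Phi$ maps all of $Z_i$ into $[p_i,q_i]$. By (3),
$$\omega(Z_i)\ge\delta_kc/96-\delta_k^2c\ge\delta_kc/100.$$
Every time $z$ with $\xi(z)\in Z_i$ is active at $\nu$.

We show that, for some $i$, all these times are lost. Otherwise choose, for $i=1,2$, a time $z_i$ that is not lost and satisfies $\xi(z_i)\in Z_i$. It is active at some fine node. Since $\Phi(\xi(z_i))\in U_i$ and fine slabs are disjoint, that node is $\nu_i$. Hence $z_i\in I$, which forces $[a_i,b_i]=I$. In $H$ we thus have
$$P_1(y)\le\xi(z_1)\qquad\text{and}\qquad\xi(z_2)\le P_2(y').$$

Now consider the split at which the branches of $\nu_1$ and $\nu_2$ separate, and let $H^*\subseteq H$ be its graph after cleaning. Both $\xi(z_1)$ and $\xi(z_2)$ lie on routes of $H^*$, because $z_i$ is active at $\nu_i$. They lie on opposite sides of a cell that is mixing in $H^*$. Hence $\xi(z_1)\le\xi(z_2)$, which contradicts (5).

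In Case 2 we associate with $I$ the times of a set $Z_i$ that is entirely lost.

The sets from Case 1 are pairwise disjoint, since they lie in different cells. The sets from Case 2 are pairwise disjoint, since their values of $\Phi$ lie in different fine slabs. So each time is counted at most twice. There are $1/(2\sigma_k)$ central cells, and the lost times have measure at least
$$\frac12\cdot\frac1{2\sigma_k}\cdot\frac{\delta_kc}{100}=\frac{\delta_k|J|}{400}.\qquad◁$$

We next bound the number of nodes of level $k$ at which a given time $z$ is lost. Let $\ell_a$ be the window length of the last node containing $z$. Let $\ell_b$ be that of the last node at which $z$ is active, if there is one. If $z$ is lost at $\nu$, then one of these two lengths lies in $(\sigma_k|J|/4,\,|J|\,]$.

The retreats of level $k$ whose windows contain $z$ lie on one branch. Any two of them are separated by a split, so the later window is at most $3/4$ as long as the earlier one. Hence $z$ is lost at no more than
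$$2\big(1+\log_{4/3}(4/\sigma_k)\big)\le2(199+10k)$$
of them.

Integrating over $z$ and using the claim, the sum of $|J|/m$ over the retreats of level $k$ with non-tiny windows is at most $800(199+10k)/\delta_k$. The walk has at most one retreat of level $k$ with a tiny window. Therefore $\mathbb E[F_k]\le800(200+10k)/\delta_k$, and (2) gives
$$\mathbb E[N_k]\le\mathbb E[F_k]+\mathbb E[F_{k+1}]+2\le\frac{800(620+30k)}{\delta_k}+2\le\delta_k^{-2}.\qquad∎$$

### 4.5 The probability of success

*Proof of Theorem 4.1.* Lemma 4.3 gives the query bound. It remains to show that one run of Explore succeeds with probability at least $2^{-96}$.

Define the *final value* of the walk as follows. If it ends at a successful call, at a dead end, or on reaching a call of value less than $1/2$, take the value of that call. Otherwise it ends because of an incorrect cleaning or because $z$ falls in a removed cell, and we take $0$.

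By Lemma 4.4, the value along the walk is a nonnegative supermartingale. A call of level $k$ decreases it in expectation by at most
$$\gamma_k\cdot\frac4{\delta_k}+\frac{2\sigma_k}{\delta_k}\le3\delta_k^3.$$
By Lemma 4.6, the expected final value is at least $1-\sum_k3\delta_k\ge0.99$. By Lemma 4.5, an unsuccessful walk has final value at most $0.96$. Hence
$$\mathbb E\big[\text{final value}\cdot\mathbf 1_{\text{success}}\big]\ge0.03.$$

In a run of Explore, let $W$ be the sum of $32^{-k}M$ over the successful calls, where $k$ is the level of the call and $M$ its value. Observation 4.2 gives $\mathbb E[W]\ge0.03$. Applying the same observation from a given call onwards, together with the supermartingale property, shows that this call and its descendants contribute at most $32^{-k}M$ to $W$ in conditional expectation.

Expand $W^2$ as a sum over ordered pairs of successful calls. A successful call paired with itself contributes $(32^{-k}M)^2$. Two distinct successful calls descend from different trials of a unique split. Given the history of a split of level $k$ and value $M$, its $32$ trials are independent, and each contributes at most $32^{-k-1}M$ to $W$ in expectation. So the pairs that separate at this split contribute at most $(32^{-k}M)^2$ in expectation.

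Summing over all calls and using Observation 4.2 with Lemmas 4.4 and 4.6, we obtain
$$\mathbb E[W^2]\le\sum_{k\ge0}32^k\delta_k^{-2}\Big(32^{-k}\cdot\frac4{\delta_k}\Big)^2=16\,\delta_0^{-4}\sum_{k\ge0}2^{-k}=2^{85}.$$
By the Cauchy–Schwarz inequality,
$$\mathbb P(W>0)\ge\frac{\mathbb E[W]^2}{\mathbb E[W^2]}\ge2^{-96}.$$
Thus one of the $2^{96}$ runs succeeds with probability at least $1-1/e>1/2$. ∎

This completes the proofs of Theorems 2.1 and 1.2.

## 5 Lower bounds

### 5.1 Adaptivity is necessary

**Theorem 5.1.** For all integers $1\le d\le L$, there is a program of width $L+1$ for which every non-adaptive $4^{-d}$-tester makes at least $\frac13\binom Ld$ queries. The same holds over the alphabet $\{0,1\}$ with $\varepsilon=4^{-d}/(L+1)$.

Theorem 1.4 follows by taking $L=4^d$, since then $w/\varepsilon=2^{\Theta(d)}$ and $\binom Ld\ge(L/d)^d\ge2^{d^2}$.

**The program.** The $n=4^L$ positions are the leaves of a complete $4$-ary tree of height $L$. A letter consists of $L+1$ bits, numbered $0,\dots,L$. The two *halves* of an internal node are the leaves below its first two children and the leaves below its last two children.

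A *selection* gives each leaf a mark in $\{0,\dots,L\}$, recursively from the root. At a node of height $t\ge1$, it either continues into all four children, or marks one half with $t$ and continues into the other two children. A leaf that it reaches gets the mark $0$. A word is accepted if, for some selection, every position marked $t$ has its bit $t$ equal to $1$.

A sequence of marks is a selection exactly when two conditions hold at every node of height $t\ge1$:

- of two adjacent positions in the same half, both or neither are marked $t$;
- the two positions on either side of its midpoint are not both marked $t$.

Both conditions involve only adjacent positions. So a program that guesses the marks and remembers the current one has width $L+1$. Reading each letter bit by bit gives a binary program of the same width. In both programs, the distance to the language is the least number of failed checks in a selection.

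**Constructing a hard distribution.** For $X\subseteq\{1,\dots,L\}$ and $b\in\{0,1\}$, we define a distribution $\mathcal D_{X,b}$. For $t\ge1$, bit $t$ of every letter is $1$ if $t\in X$ and $0$ otherwise. Label the root with $b$, and label the rest of the tree from the top down, with independent uniform choices:

- a node whose height is not in $X$ passes its label to its four children;
- a node whose height is in $X$ labels its children $1100$ or $0011$ if its own label is $1$, and $1010$ or $0101$ if it is $0$.

Bit $0$ of each letter is the label of its leaf.

**Lemma 5.2.** Words drawn from $\mathcal D_{X,1}$ are accepted. Words drawn from $\mathcal D_{X,0}$ are at distance at least $4^{L-|X|}$ from the language.

*Proof.* If $b=1$, take the selection that continues exactly into the children labelled $1$.

For $b=0$, we show by induction that a selection reaching a node of height $t$ with label $0$ fails at least $4^{t-|X\cap\{1,\dots,t\}|}$ checks below it. This is clear at a leaf. If $t\in X$, the selection continues into at least one child labelled $0$. If $t\notin X$, each of the four children has label $0$, and it is either entered or has all its $4^{t-1}$ checks fail. ∎

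Fix a set $Q$ of positions. A leaf is *$X$-informative* if it belongs to $Q$. An internal node is *$X$-informative* if it has at least two such children, or if it has one and its height is not in $X$.

**Lemma 5.3.** If the root is not $X$-informative, the letters in $Q$ have the same law under $\mathcal D_{X,0}$ and $\mathcal D_{X,1}$. Moreover, the root is $X$-informative for at most $|Q|$ sets $X$.

*Proof.* We show by induction that the law of the queried letters below a non-informative node does not depend on its label. Given the labels of the children, their subtrees are independent, and by induction only the labels of informative children matter. There is at most one such child. If there is one, the height of the node is in $X$, and that child's label is uniform whatever the label of the node.

For the second statement, we count as in Pajor's proof of the Sauer–Shelah lemma [15]. For a node $v$ of height $t$, let $\mathcal F(v)$ be the family of sets $X\subseteq\{1,\dots,t\}$ for which $v$ is $X$-informative. A set $Y\subseteq\{1,\dots,t-1\}$ belongs to $\mathcal F(v)$ exactly when it belongs to the family of at least one child. The set $Y\cup\{t\}$ belongs to $\mathcal F(v)$ exactly when $Y$ belongs to the families of at least two children. Hence $|\mathcal F(v)|$ is at most the sum of the sizes of the children's families. At the leaves these sizes add up to $|Q|$. ∎

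*Proof of Theorem 5.1.* Consider a non-adaptive tester making $q$ queries. In the binary case, we reveal the whole letter containing each queried bit. By Lemma 5.3 and averaging, there is a set $X$ of size $d$ for which the root is $X$-informative with probability at most $q/\binom Ld$ over the tester's coins. The acceptance probabilities under $\mathcal D_{X,0}$ and $\mathcal D_{X,1}$ differ by at most this amount. By Lemma 5.2 they must differ by at least $1/3$. ∎

### 5.2 A polynomial dependence on the width is necessary

Already for regular languages, $\Omega(1/\varepsilon)$ queries are needed [1]. Over general alphabets, the dependence on $w$ in Theorem 1.2 is also optimal up to the exponent.

**Proposition 5.4.** For every $L\ge1$, there is a program of width $2L$ over $\{0,1\}^L$ for which every $\frac18$-tester, even adaptive and with two-sided error, makes at least $L/4$ queries.

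*Proof.* Let $n$ be a large multiple of $2^L$. A *$t$-block* is an aligned interval of $2^t$ positions. The program accepts if, for some $t\in\{1,\dots,L\}$, bit $t$ is constant on each $t$-block. It remembers $t$ and one bit.

Under $\mathcal D_0$, for every $t$, bit $t$ is drawn independently and uniformly once for each $(t-1)$-block. Making it constant on each $t$-block takes $n/4$ changes in expectation. By the law of large numbers, for large $n$ the word is $\frac18$-far with probability at least $11/12$. The distribution $\mathcal D_t$ is the same, except that bit $t$ is drawn once for each $t$-block. Its words are accepted.

The executions of a tester under $\mathcal D_0$ and $\mathcal D_t$ can be coupled until it queries both halves of some $t$-block. A set of $q$ positions meets both halves of at most $q$ blocks, over all $t$ together. So for some $t$, the coupling fails with probability at most $q/L$. The acceptance probabilities must differ by at least $2/3-(1/3+1/12)=1/4$, hence $q\ge L/4$. ∎

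## 6 Conclusion

Read-once branching programs of width $w$ can be tested with $(w/\varepsilon)^{O(1)}$ queries, and every tester that achieves this for all programs must be adaptive. Both results concern nondeterministic programs. The upper bound follows from a statement about finding cuts in arbitrary weighted acyclic graphs.

Three questions remain. The first is the right exponent, and in particular whether $w^{O(1)}\cdot\tilde O(1/\varepsilon)$ queries suffice. The second is whether non-adaptive testers can match the quasipolynomial bound of Theorem 1.4. The third is whether Theorem 2.1 holds for graphs with cycles, which would give a polynomial tester for $st$-connectivity in the orientation model [6]. Our proof uses acyclicity both for cleaning and for the time line.

## References

1. N. Alon, M. Krivelevich, I. Newman and M. Szegedy. Regular languages are testable with a constant number of queries. *SIAM J. Comput.* 30(6), 2001.
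2. A. Andoni, R. Krauthgamer and K. Onak. Polylogarithmic approximation for edit distance and the asymmetric query complexity. *FOCS*, 2010.
3. G. Bathie, N. Fijalkow and C. Mascle. The trichotomy of regular property testing. *ICALP*, 2025. Full version: arXiv:2504.19152.
4. G. Bathie and T. Starikovskaya. Property testing of regular languages with applications to streaming property testing of visibly pushdown languages. *ICALP*, 2021.
5. B. Bollig. Property testing and the branching program size of Boolean functions. *FCT*, 2005.
6. S. Chakraborty, E. Fischer, O. Lachish, A. Matsliah and I. Newman. Testing $st$-connectivity. *APPROX–RANDOM*, 2007.
7. E. Fischer, Y. Goldhirsh and O. Lachish. Testing formula satisfaction. *SWAT*, 2012. Full version: arXiv:1204.3413.
8. E. Fischer, I. Newman and J. Sgall. Functions that have read-twice constant width branching programs are not necessarily testable. *Random Structures & Algorithms* 24(2), 2004.
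9. O. Goldreich, S. Goldwasser and D. Ron. Property testing and its connection to learning and approximation. *J. ACM* 45(4), 1998.
10. T. Jackman, D. Palit and S. Raskhodnikova. Query complexity of testing structured parenthesis languages. arXiv:2609.37431, 2026.
11. H. Kahn and T. E. Harris. Estimation of particle transmission by random sampling. *National Bureau of Standards Applied Mathematics Series* 12, 1951.
12. O. Lachish, I. Newman and A. Shapira. Space complexity vs. query complexity. *Computational Complexity* 17, 2008. Also ECCC TR06-103.
13. I. Newman. Testing membership in languages that have small width branching programs. *SIAM J. Comput.* 31(5), 2002.
14. I. Newman. Property testing of massively parametrized problems – a survey. In *Property Testing*, Springer, 2010.
15. A. Pajor. *Sous-espaces $\ell_1^n$ des espaces de Banach*. Hermann, 1985.
16. H. Strauss. Near-optimal bounds for testing residual-string equality and parenthesis languages. arXiv:2609.35746, 2026.
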